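\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Exp}{\mathbf{E}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\fM}{\mathfrak{M}}
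\DeclareMathOperator{\meas}{meas}

\title{Chevalley's theorem for random Diophantine systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over a finite field, a system of forms has a non-trivial zero as soon as the number $n$ of variables exceeds the sum $D$ of the degrees. Over the rationals the Hasse principle is conjectured for smooth systems in essentially the same range, whereas the circle method meets the square-root barrier at $n=2D$. We prove that forms of bounded degrees, all at least $2$, with independent random coefficients $\pm1$ have a non-trivial common integer zero with probability $1+O(n^{-1/2})$ whenever $n>D$, however many equations there are. This applies in particular to $R$ quadratic forms in $2R+1$ variables. We also determine the size of the least solution when $D/n$ tends to a limit in $(0,1)$, and we show that for $D\geq n$ there is typically no solution of size at most $\exp(n^{1/5})$.
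\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $d\geq2$ be fixed, let $\bd=(d_1,\dots,d_R)$ be a tuple of integers with $2\leq d_i\leq d$, and put $D=d_1+\dots+d_R$. We write $\mathbb{S}_{\bd,n}$ for the set of systems $\bF=(f_1,\dots,f_R)$ in which $f_i$ is a form of degree $d_i$ in $n$ variables, every monomial of that degree having coefficient $1$ or $-1$. This article is concerned with the proportion
\[
\varrho_{\bd,n}=\frac{\#\{\bF\in\mathbb{S}_{\bd,n}:\bF(\bx)=\mathbf{0}\text{ for some non-zero }\bx\in\Z^n\}}{\#\mathbb{S}_{\bd,n}},
\]
when $n$ is large and $R$ may be comparable to $n$.

The critical inequality is $n>D$. By Chevalley's theorem \cite{Ch} it guarantees a non-trivial zero over every finite field. It is also the condition for a smooth complete intersection of multidegree $\bd$ in $\mathbb{P}^{n-1}$ to be Fano. In dimension at least $3$ such a variety has no Brauer--Manin obstruction \cite[Appendix~A]{PV}, so Colliot-Th\'el\`ene's conjecture \cite{CT} predicts that it satisfies the Hasse principle. One is thus led to ask whether $\varrho_{\bd,n}\to1$ throughout the range $n>D$.

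The results available for individual systems need many more variables. For smooth systems of $R$ forms of degree $d$, Birch \cite{Bi} proved the Hasse principle when $n\geq(d-1)2^{d-1}R(R+1)+R$, and Browning and Heath-Brown \cite{BH} extended his method to unequal degrees. Rydin Myerson obtained bounds that are linear in $R$, namely $n\geq9R$ for $d=2$, $n\geq25R$ for $d=3$, and $n>(d2^d+1)R$ for systems in a Zariski open set \cite{RM1,RM2,RM3}. Very recently Kim and Yeon \cite{KY} reached $n\geq4R+1$ for quadratic forms. This is the range $n>2D$ that corresponds to square-root cancellation in the circle method.

For a single equation one can do better on average. Poonen and Voloch \cite{PV} conjectured that almost all Fano hypersurfaces of given degree and dimension, ordered by height, satisfy the Hasse principle. After work of Br\"udern and Dietmann \cite{BD} on diagonal equations, this was proved by Browning, Le Boudec and Sawin \cite{BLS}, apart from the case of cubic surfaces, which is due to Browning and Zanoli \cite{BZ}. Forms with coefficients $\pm1$ were studied by Browning and Sawin \cite{BS}. They show that one such form of degree $d\to\infty$ in at least $d+\log d+1$ variables usually has a non-trivial zero, with coordinates in $\{-1,0,1\}$.

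Our main result answers the question above, uniformly in the number of equations.

\begin{theorem}\label{thm:main}
Let $2\leq d_1,\dots,d_R\leq d$ and $n>D$. Then
\[
\varrho_{\bd,n}=1+O(n^{-1/2}),
\]
where the implied constant depends only on $d$.
\end{theorem}

The most delicate case is that of quadratic forms, where we need half as many variables as \cite{KY}.

\begin{corollary}
With probability $1+O(R^{-1/2})$, a system of $R$ quadratic forms in $2R+1$ variables with independent uniform coefficients $\pm1$ has a non-trivial integer zero.
\end{corollary}

We actually obtain information about the least solution, which is recorded in Theorem~\ref{thm:height}. If $D/n\to\alpha\in(0,1)$ then its typical size is $n^{\alpha/(2-2\alpha)+o(1)}$. If $D\geq n$ then there is typically no solution of size at most $\exp(n^{1/5})$. Thus $D/n=1$ is a sharp threshold for the existence of solutions of that size. We do not prove that there are no solutions at all when $D\geq n$. This is the Calabi--Yau and general type range, and our method says nothing about very large points there.

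The proof is a second moment computation over the coefficients, as in \cite{BD,BLS,BS} and in work on random linear problems over the integers \cite{AAP,BCP}. The new difficulty is that the correlation between two candidate solutions is raised to the power $R$. We therefore need to control its large deviations, down to the probability of a single pair of points. We describe the correlation by Fourier level sets, following Hal\'asz \cite{Ha}, and we count the vectors for which it is large, in the spirit of \cite{FJLS}. The very largest correlations are then excluded by means of the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS}.

\section{Plan of the proof}\label{sec:plan}

From now on $\bF$ is a uniformly random element of $\mathbb{S}_{\bd,n}$, and $n$ is sufficiently large. We write $|\cdot|$ for the Euclidean norm, $|\cdot|_\infty$ for the supremum norm and $\|\cdot\|$ for the distance to the nearest integer. The expectation of a random variable $W$ multiplied by the indicator function of an event $\mathcal{E}$ is denoted by $\Exp[W;\mathcal{E}]$. Implied constants, and the rates of decay in $o(\cdot)$, may depend on $d$ and on the constants $\alpha,\gamma$ below, but never on $R$.

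Let $\fM(\bF)$ be the least value of $|\bx|_\infty$ at a non-trivial integer zero of $\bF$, with $\fM(\bF)=\infty$ if there is none. Theorem~\ref{thm:main} is contained in the first part of the following result.

\begin{theorem}\label{thm:height}
Let $2\leq d_1,\dots,d_R\leq d$.
\begin{enumerate}
\item[(i)] If $D<n$ then $\Prob(\fM(\bF)>n^n)\ll n^{-1/2}$.
\item[(ii)] If $n\to\infty$ and $D/n\to\alpha_0\in(0,1)$, then $\log\fM(\bF)/\log n$ converges in probability to $\alpha_0/(2-2\alpha_0)$.
\item[(iii)] If $D\geq n$ then $\Prob(\fM(\bF)\leq\exp(n^{1/5}))\ll2^{-n/(2d)}$.
\end{enumerate}
\end{theorem}

We look for solutions in the box $\cB=[-X,X]^n\cap\Z^n$, in one of two settings:
\begin{enumerate}
\item[(I)] $\alpha=1$ and $X=n^n$;
\item[(II)] $\alpha\in(0,1)$ and $X=\lfloor n^\gamma\rfloor$, where $\alpha$ and $\gamma>\alpha/(2-2\alpha)$ are fixed.
\end{enumerate}
Let $2\leq e\leq d$ and let $f$ be a random form of degree $e$ with coefficients $\pm1$. We set
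\[
p_e(\bx)=\Prob(f(\bx)=0),\qquad p_e(\bx,\by)=\Prob(f(\bx)=f(\by)=0),\qquad
g_e(\bx,\by)=\frac{p_e(\bx,\by)}{p_e(\bx)p_e(\by)},
\]
and $S_e=n^{e/2}X^e$. Unless stated otherwise, a random point of $\cB$ is uniformly distributed. Most of our work goes into the following bound for a high moment of the correlation $g_e$.

\begin{proposition}\label{prop:moment}
In each of the settings {\rm (I)} and {\rm (II)} there is a set $\cG\subset\cB$ of primitive vectors, of density $\mu=\#\cG/\#\cB\gg1$, with the following property. For all $\bx\in\cG$ and $2\leq e\leq d$ we have $p_e(\bx)\geq1/(2S_e)$ and
\[
\Exp_{\by}\left[g_e(\bx,\by)^{\alpha n/e};\ \by\in\cG,\ \by\neq\pm\bx\right]\leq\mu+O(n^{-1/2}).
\]
\end{proposition}

After some preparation in Section~\ref{sec:tools}, we construct $\cG$ in Section~\ref{sec:good} and prove the moment bound in Section~\ref{sec:pairs}. The lower bounds for $\fM(\bF)$ come from our second proposition. Its proof, in Section~\ref{sec:small}, is independent of the rest of the paper.

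\begin{proposition}\label{prop:small}
Let $X$ be any integer with $1\leq X\leq\exp(n^{1/5})$, and put $\Omega=n^{1/2}/((\log nX)^2\log n)$. Then
\[
\Prob(\fM(\bF)\leq X)\leq\exp(o(n))\left(2^{-R}+(2X+1)^{\max\{n-D,0\}}\Omega^{-D}\right).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
We work in setting (I) or (II), and suppose that $D<n$ and $D\leq\alpha n$. Consider the weighted count
\[
Z=\frac1{\#\cB}\sum_{\substack{\bx\in\cG\\ \bF(\bx)=\mathbf{0}}}\ \prod_{i=1}^R\frac1{p_{d_i}(\bx)}.
\]
Since the forms are independent,
\[
\Exp Z=\mu,\qquad \Exp Z^2=\Exp_{\bx,\by}\Big[\prod_{i=1}^Rg_{d_i}(\bx,\by);\ \bx,\by\in\cG\Big].
\]
In both settings $n^{D/2}\leq X^{n-D}$, and $R\leq n/2$. The pairs $\by=\pm\bx$ therefore contribute at most $2(2X)^{-n}2^Rn^{D/2}X^D\leq2^{1-n/2}$. For the other pairs we use the weighted inequality of arithmetic and geometric means,
\[
\prod_{i=1}^Rg_{d_i}\leq1-\frac{D}{\alpha n}+\sum_{i=1}^R\frac{d_i}{\alpha n}\,g_{d_i}^{\alpha n/d_i}.
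\]
Proposition~\ref{prop:moment} now gives $\Exp Z^2\leq\mu^2+O(n^{-1/2})$, and Chebyshev's inequality yields
\[
\Prob(\fM(\bF)>X)\leq\Prob(Z=0)\ll n^{-1/2}.
\]
In setting (I) this is (i). Given $\gamma>\alpha_0/(2-2\alpha_0)$, setting (II) with $\alpha$ slightly larger than $\alpha_0$ gives the upper bound in (ii).

For the lower bounds we note that $R\geq D/d\gg n$. If $X=\lfloor n^\gamma\rfloor$ then $\Omega=n^{1/2-o(1)}$, so the second term in Proposition~\ref{prop:small} is $n^{(\gamma(1-\alpha_0)-\alpha_0/2+o(1))n}$. Taking $0<\gamma<\alpha_0/(2-2\alpha_0)$ completes the proof of (ii). If $X=\lfloor\exp(n^{1/5})\rfloor$ then $\Omega\to\infty$, and (iii) follows.
\end{proof}

\section{Lattices and angles}\label{sec:tools}

Throughout Sections~\ref{sec:tools}--\ref{sec:pairs} we are in setting (I) or (II), and we put
\[
\cL=\log n,\qquad Q=\exp(\cL^{1/2}).
\]
Thus $Q$ exceeds every fixed power of $\cL$, and every fixed power of $Q$ is $o(X)$ and $n^{o(1)}$.

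\subsection{Lattice points in the plane}

Let $z$ be a uniformly random integer in $[-X,X]$. For $t\in\R$ and $\delta>0$ we define
\[
\kappa(t,\delta)=\sup_{\theta\in\R}\Prob(\|tz-\theta\|\leq\delta).
\]
We need a version of the standard fact that this is large only near rationals with small denominator.

\begin{lemma}\label{lem:major}
If $\kappa=\kappa(t,\delta)>17\max\{\delta,1/X\}$, then there is an integer $1\leq q\leq4/\kappa$ with $\|qt\|\leq4\delta/(\kappa X)$.
\end{lemma}

\begin{proof}
The parallelogram of pairs $(z,a)$ with $|z|\leq2X$ and $|tz-a|\leq2\delta$ has area $16X\delta$. On taking differences we see that it contains at least $\kappa(2X+1)$ integer points with distinct first coordinates. If its integer points were not collinear, Pick's theorem would bound their number by $32X\delta+2<2\kappa X$. They are therefore the points $j(q,a)$ with $|j|\leq J$, for some $q\geq1$ and $J\geq\kappa X/2$. It remains to note that $Jq\leq2X$ and $J|qt-a|\leq2\delta$.
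\end{proof}

\begin{lemma}\label{lem:relation}
Let $m\leq n$ and let $\bx,\by\in[-X,X]^m\cap\Z^m$ be linearly independent. Suppose that $\langle\ba,\bx\rangle$ takes at least $X/n$ values for $\ba\in\Z^m$ with $|\ba|_\infty\leq n^3$. Then there is $\ba\in\Z^m$ with $|\ba|\leq n^{10}$, $\langle\ba,\bx\rangle=0$ and $\langle\ba,\by\rangle\neq0$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of points $(\langle\ba,\bx\rangle,\langle\ba,\by\rangle)$ with $|\ba|_\infty\leq n^3$. It spans $\R^2$. Choose $v_1,v_2\in\Sigma$ with $|\det(v_1,v_2)|$ maximal. By Cramer's rule, every point of $\Sigma$ has coordinates in $[-1,1]$ in this basis. The sets $\Sigma+3iv_1+3jv_2$ with $0\leq i,j<n^6$ are thus disjoint. They provide at least $n^{11}X$ distinct points $(\langle\ba,\bx\rangle,\langle\ba,\by\rangle)$ with $|\ba|_\infty\leq6n^9$. The first coordinate takes at most $12n^{10}X+1$ values, so two of these points share it. The difference of the corresponding vectors $\ba$ has the required properties.
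\end{proof}

\subsection{An interpolation inequality}

For a lattice $\Gamma$ in a Euclidean space we write $\Theta_\Gamma(A)=\sum_{v\in\Gamma}\exp(-\pi A^2|v|^2)$. We use the reverse Minkowski theorem \cite[Theorem~1.2]{RS} in the following form.

\begin{lemma}[Regev and Stephens-Davidowitz]\label{lem:RS}
Let $\tau=20(\log N+2)$. If $\Gamma$ has rank at most $N$ and all its sublattices have determinant at least $1$, then $\Theta_\Gamma(\tau)\leq3/2$.
\end{lemma}

It implies that $\log\Theta_\Gamma$ is nearly convex as a function of $\log A$, which has the following consequence.

\begin{lemma}\label{lem:convex}
Let $w,w'\in\Z^N$ be linearly independent, let $\tau$ be as above, and put
\[
W(A)=\int_{[0,1]^2}\sum_{z\in\Z^N}\exp(-\pi A^2|sw+tw'-z|^2)\,\mathrm{d}s\,\mathrm{d}t.
\]
If $A=\tau^2A_1^{1-\lambda}A_2^\lambda$ with $0\leq\lambda\leq1$, then $W(A)\leq W(A_1)^{1-\lambda}W(A_2)^\lambda$.
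\end{lemma}

\begin{proof}
Let $\Gamma$ be the projection of $\Z^N$ to the orthogonal complement of $\R w+\R w'$. This is a lattice. Unfolding the integral gives $W(A)=cA^{-2}\Theta_\Gamma(A)$, with $c$ independent of $A$. As $\tau^4\geq9/4$, it is enough to show that every lattice $\Gamma$ of rank at most $N$ satisfies
\begin{equation}\label{eq:convex}
\Theta_\Gamma(A)\leq\tfrac94\,\Theta_\Gamma(A_1)^{1-\lambda}\Theta_\Gamma(A_2)^\lambda.
\end{equation}
After rescaling $\Gamma$ we may assume that $A=\tau$, so that $A_1^{1-\lambda}A_2^\lambda=1/\tau$.

Let $\Gamma_0\subset\Gamma$ be a sublattice of least determinant, the zero lattice having determinant $1$, and let $j$ be its rank. Then $\Gamma_0$ is primitive, and every sublattice of the projected lattice $\Gamma/\Gamma_0$ has determinant at least $1$. The same is true of the dual $\Gamma_0^*$, because its primitive sublattices are the duals of quotients $\Gamma_0/\Gamma_1$, and these duals have determinant $\det\Gamma_1/\det\Gamma_0$. Lemma~\ref{lem:RS} therefore applies to both lattices.

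By Poisson summation we have $\Theta_{\Gamma_0}(B)=B^{-j}\Theta_{\Gamma_0^*}(1/B)/\det\Gamma_0$, and the Gaussian sum over any translate of $\Gamma_0$ is at most $\Theta_{\Gamma_0}(B)$. Hence
\[
\Theta_\Gamma(\tau)\leq\Theta_{\Gamma/\Gamma_0}(\tau)\,\Theta_{\Gamma_0}(\tau)\leq\tfrac32\,\Theta_{\Gamma_0}(1/\tau)\leq\tfrac94\,\tau^j/\det\Gamma_0.
\]
The same formula gives $\Theta_\Gamma(A_i)\geq\Theta_{\Gamma_0}(A_i)\geq A_i^{-j}/\det\Gamma_0$, and \eqref{eq:convex} follows.
\end{proof}

\subsection{The angle between two points}

Fix a non-zero vector $\bx$. Let $\vartheta=\vartheta(\by)\in[0,\pi/2]$ be the angle between the lines $\R\bx$ and $\R\by$, and set
\[
\Psi(\by)=(1-\cos^4\vartheta)^{-n/4},\qquad
\mathcal{A}=\left\{\by\in\cB:\left||\by|^2-nX^2/3\right|\leq nX^2/300\right\}.
\]

\begin{lemma}\label{lem:angle}
For $u\geq1/(2Q)$ we have $\Prob(\by\in\mathcal{A},\ \sin\vartheta\leq u)\ll n(1.21u)^{n-1}$. Moreover
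\[
\Exp\left[\Psi(\by);\ \by\in\mathcal{A},\ \sin\vartheta\geq1/(2Q),\ \cos\vartheta\geq n^{-2/5}\right]\ll\exp(-n^{1/5}/10).
\]
\end{lemma}

\begin{proof}
The unit cubes centred at the points counted in the first assertion lie in a cylinder with axis $\R\bx$, length $O(n^{1/2}X)$ and radius $uX(1.01n/3)^{1/2}+n^{1/2}$. The unit ball of $\R^m$ has volume at most $(2\pi\exp(1)/m)^{m/2}$. Since $uX\to\infty$ and $(2\pi\exp(1)\cdot1.01/12)^{1/2}<1.2$, the first assertion follows.

If $u/1.1<\sin\vartheta\leq u\leq1/2$ then $\Psi\leq(1.1/u)^{n/2}$. As $1.21(1.1u)^{1/2}<0.9$, summing over $O(\cL)$ such ranges shows that the points with $\sin\vartheta\leq1/2$ contribute $O(n^2\,0.9^n)$ to the expectation. For the other points we have $\cos^2\vartheta\leq3/4$, and so $\Psi\leq\exp(0.3n\cos^2\vartheta)$. Each coordinate satisfies $\Exp\exp(\lambda y_i)\leq\exp(\lambda^2(X+1/2)^2/6)$. Chernoff's bound, applied to $\langle\bx,\by\rangle$, thus gives
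\[
\Prob(\by\in\mathcal{A},\ \cos\vartheta\geq v)\leq2\exp(-0.45nv^2).
\]
Partial integration over $v\geq n^{-2/5}$ finishes the proof.
\end{proof}

\section{A positive proportion of points are good}\label{sec:good}

\subsection{Good points}

We introduce the parameters
\[
k=\lfloor n/\cL^{12}\rfloor,\qquad h=\lfloor\cL^{14}\rfloor,\qquad M=\lfloor\cL^8\rfloor.
\]
A \emph{block} is one of the sets $I_j=\{(j-1)k+1,\dots,jk\}$ with $1\leq j\leq n/k$. Given distinct blocks $I,I',\dots$, we let $\cM(I,I',\dots)$ be the set of monomials formed by multiplying one variable from each of them. We also fix disjoint intervals $J_0,\dots,J_M\subset(n/2,n]$, each consisting of $\lfloor n/(3M)\rfloor$ integers. Each of them contains a block. Finally we put
\begin{equation}\label{eq:phi}
\varphi(\theta)=\frac{3+\cos2\pi\theta}4=1-\frac{\sin^2\pi\theta}2\geq\exp(-\pi^2\|\theta\|^2).
\end{equation}

\begin{definition}
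Let $c_0>0$ be sufficiently small in terms of $d$. A point $\bx\in\cB$ is \emph{good} if it has the following properties.
\begin{enumerate}
\item[(G1)] It is primitive, $\left||\bx|^2-nX^2/3\right|\leq nX^2/600$, and the number of its odd coordinates is divisible by $2\cdot d!$.
\item[(G2)] If $2\leq a\leq d$ and $\cM$ is formed from $a$ distinct blocks, then for all $u\in\R$,
\[
\sum_{m\in\cM}\|u\,m(\bx)\|^2\geq c_0k^a\min\{1,X^a\|u\|\}^2.
\]
\item[(G3)] For each block $I$ and each $t\in\R$, the inequality
\[
\sum_{i\in I}\|tzx_i\|^2\geq c_0k\min\{1,X\|tz\|\}^2
\]
holds for all integers $|z|\leq2X$, with at most $X\exp(-\cL^{31})$ exceptions.
\item[(G4)] Let $p$ be a prime with $4X<p\leq n^{3n}$. Let $a_1,\dots,a_h$ be integers whose $3^h$ linear combinations with coefficients in $\{-1,0,1\}$ are distinct modulo $p$. Then
\[
\frac1p\sum_{z\bmod p}\ \prod_{j=1}^h\prod_{i\in I_1}\varphi(a_jx_iz/p)\leq\frac{\exp(\cL^{28})}X.
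\]
\item[(G5)] The sums $\sum_{i\leq n/2}a_ix_i$ with integers $|a_i|\leq n^3$ take at least $X/n$ values, and for $0\leq b\leq M$,
\[
\int_0^1\exp\Big(-\sum_{j\in J_b}\|ux_j\|^2\Big)\mathrm{d}u\leq n\left(X^{-1}+\exp(-\#J_b/80)\right).
\]
\end{enumerate}
We let $\cG$ be the set of good points.
\end{definition}

Property (G3) is a weak form of (G2) in degree one. Exceptions have to be allowed, since in setting (I) a block has fewer than $\log X$ elements. In Section~\ref{sec:pairs}, properties (G3) and (G4) are needed only for quadratic forms.

\begin{lemma}\label{lem:good}
We have $\#\cG\gg\#\cB$.
\end{lemma}

\begin{proof}
The divisibility condition in (G1) holds with probability $1/(2\cdot d!)+o(1)$, and the rest of (G1) holds with probability $1-o(1)$. We show that each of (G2)--(G5) also holds with probability $1-o(1)$.

We start from the inequality
\begin{equation}\label{eq:mean}
\Exp\|\theta x_i\|^2\geq\tfrac1{40}\min\{1,X\|\theta\|\}^2.
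\end{equation}
This is clear if $X\|\theta\|\leq1/2$. Otherwise it follows from $\Exp\cos2\pi\theta x_i\leq1/2$ and $1-\cos2\pi v\leq2\pi^2\|v\|^2$. Since $\|\theta x_i\|\leq\min\{1,X\|\theta\|\}$, Hoeffding's inequality shows that for given $\theta$ and a given block $I$,
\begin{equation}\label{eq:hoeffding}
\frac1k\sum_{i\in I}\|\theta x_i\|^2\geq\tfrac1{80}\min\{1,X\|\theta\|\}^2
\end{equation}
with probability at least $1-\exp(-k/3200)$. Taking $\theta=1/(2X)$, we may assume that $\sum_{i\in I}x_i^2\geq kX^2/80$ for all blocks. This settles the case $X\|tz\|\leq1/2$ of (G3), and the case $a=2$, $X^2\|u\|\leq1/2$ of (G2).

Let $\mathcal{U}$ be the set of multiples of $1/(nX^2)$ in $\R/\Z$, so that $\#\mathcal{U}\leq n^{3n}$. Put $H=\lfloor\cL^{32}\rfloor$. We call $u\in\mathcal{U}$ \emph{major} if $\kappa(u,2^H/X)>10^{-H}$, and \emph{minor} otherwise. There are $\exp(O(H))$ major points. This follows from Lemma~\ref{lem:major} if $X>17\cdot20^H$, and it is trivial otherwise.

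\emph{Property {\rm (G3)}.} We claim that with probability $1-o(1)$, for every $u\in\mathcal{U}$ and every block $I$, at most $X\exp(-\cL^{31})$ integers $|z|\leq2X$ satisfy
\begin{equation}\label{eq:badz}
X\|uz\|\geq1/3\quad\text{and}\quad\sum_{i\in I}\|uzx_i\|^2<k/1000.
\end{equation}
This implies (G3) with the constant $10^{-4}$, because replacing $t$ by the nearest $u\in\mathcal{U}$ changes $X\|tz\|$ and each $\|tzx_i\|$ by at most $2/n$.

By \eqref{eq:hoeffding}, the expected number of solutions of \eqref{eq:badz} is at most $5X\exp(-k/3200)$. Markov's inequality and a union bound prove the claim for all major $u$.

Now let $u$ be minor. We reveal the $x_i$ with $i\in I$ one at a time, and sort their indices into groups. An index $i$ is added to the current group $B$ if
\[
\Big\|ux_i-\sum_{j\in B}\varepsilon_jux_j\Big\|>2^H/X\quad\text{for all }\varepsilon_j\in\{-1,0,1\},
\]
and it is discarded otherwise. When the group reaches size $H$ we start a new one. Each index is discarded with conditional probability at most $3^H10^{-H}\leq3^{-H}$. We thus obtain at least $k/(3H)$ complete groups, except with probability at most $2^k3^{-Hk/2}$. This probability is small enough for a union bound over all $u$ and $I$.

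Let $B$ be a complete group. On expanding the product $\prod_{i\in B}\varphi(ux_iz)$, we find that its average over $|z|\leq2X$ is at most $(3/4)^H+2^{-H}$. By \eqref{eq:phi}, the proportion of $z$ with $\sum_{i\in B}\|uzx_i\|^2\leq H/100$ is therefore at most $\exp(-H/10)$. So all but $5Xk\exp(-H/10)$ values of $z$ satisfy $\sum_{i\in I}\|uzx_i\|^2\geq k/300$, and the claim is proved.

\emph{Property {\rm (G2)}.} We shall use the concavity inequality
\begin{equation}\label{eq:concave}
\min\{1,Av\}\geq(v/w)\min\{1,Aw\}\qquad(0\leq v\leq w,\ w>0,\ A\geq1).
\end{equation}
Let $I,I'$ be distinct blocks, and fix coordinates $(x_i)_{i\in I}$ that satisfy (G3) with the constant $10^{-4}$. Let $u\in\mathcal{U}$ with $X^2\|u\|\geq1/3$. By \eqref{eq:hoeffding} and \eqref{eq:concave}, the inequality
\[
\frac1k\sum_{j\in I'}\min\{1,X\|ux_j\|\}^2\geq\frac1{720}
\]
fails with probability at most $\exp(-k/3200)$. If $u$ is minor, it fails with probability at most $2^k10^{-Hk/2}$. The probability that more than $k/2000$ of the $x_j$ with $j\in I'$ are exceptions in (G3), for $t=u$, is at most $2^k\exp(-\cL^{31}k/2000)$. Hence, with probability $1-o(1)$, we have $\sum_{i\in I,j\in I'}\|ux_ix_j\|^2\gg k^2$ for all these $u$ and all $I\neq I'$. Approximating by points of $\mathcal{U}$ gives (G2) for $a=2$, with an absolute constant $c_1$.

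The remaining cases follow from this one. Since $\|ux_ix_j\|\leq\min\{1,X\|ux_i\|\}$, we have shown that the inequality
\begin{equation}\label{eq:step}
\frac1k\sum_{i\in I}\min\{1,X^{a-1}\|ux_i\|\}^2\geq c_1\min\{1,X^a\|u\|\}^2
\end{equation}
holds for $a=2$, all $u$ and all blocks $I$. Applying \eqref{eq:concave} with $v=\min\{1,X\|ux_i\|\}$, $w=\min\{1,X^2\|u\|\}$ and $A=X^{a-2}$ extends \eqref{eq:step} to every $a\geq2$. Induction on $a$ now gives (G2) with the constant $c_1^{a-1}$.

\emph{Property {\rm (G4)}.} Fix $p$ and $a_1,\dots,a_h$, and let $\Phi(\bx)$ be the left-hand side in (G4). Let $\beta=\sum_j\varepsilon_ja_j\bmod p$, where the $\varepsilon_j$ are independent and equal to $0,1,-1$ with probabilities $3/4,1/8,1/8$. Then $\beta$ takes no value with probability greater than $(3/4)^h$. Moreover $\Phi(\bx)$ is the probability that $\sum_{i\in I_1}\beta_ix_i\equiv0\bmod p$, where the $\beta_i$ are independent copies of $\beta$.

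Let $m=\lfloor k/2\rfloor$, and let $\mathbf{B}$ be an $m\times k$ matrix over $\mathbb{F}_p$ whose entries are independent copies of $\beta$. As $p>2X$, we have $\Exp\,\Phi(\bx)^m\leq\Exp X^{-\operatorname{rank}\mathbf{B}}$. A vector in a given subspace of dimension less than $m$ is determined by $m$ suitable coordinates (compare \cite{Od}). Each row therefore lies in the span of the previous rows with conditional probability at most $(3/4)^{h(k-m)}\leq1/X$. Thus $\Exp\,\Phi(\bx)^m\leq(2/X)^m$, and
\[
\Prob\left(\Phi(\bx)>\exp(\cL^{28})/X\right)\leq\exp(-n\cL^{16}/3).
\]
There are only $\exp(O(n\cL^{15}))$ choices for $p$ and the residues $a_j$.

\emph{Property {\rm (G5)}.} Choose two coefficient vectors $(a_i)$ independently and uniformly. The probability that they give the same sum has mean at most $n^{-3\lfloor n/2\rfloor}+1/X\leq2/X$ over $\bx$, and the number of distinct sums is at least its reciprocal. By \eqref{eq:mean}, each integral in (G5) has mean at most $2/X+\exp(-\#J_b/80)$. Markov's inequality shows that (G5) fails with probability $O(M/n)$.
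\end{proof}

\subsection{The probability of vanishing at a good point}

From now until the end of Section~\ref{sec:pairs} we fix $2\leq e\leq d$ and write $S=S_e$. Let $\cM_e$ be the set of all monomials of degree $e$, and let $\nu(\bx)=(m(\bx))_{m\in\cM_e}$. For $\bx,\by\in\cB$ we have $|\nu(\bx)|\leq S$ and
\begin{equation}\label{eq:inner}
e!\,\langle\nu(\bx),\nu(\by)\rangle=\langle\bx,\by\rangle^e+O(S^2/n),
\end{equation}
since only $O(n^{e-1})$ monomials have a repeated variable. In particular $|\nu(\bx)|\gg S$ for good $\bx$. We shall often use the inequality
\begin{equation}\label{eq:cos}
|\cos\pi\theta|\leq\exp(-\pi^2\|\theta\|^2/2).
\end{equation}

\begin{lemma}\label{lem:one}
If $\bx$ is good, then $f(\bx)$ is even for every form $f$ of degree $e$ with coefficients $\pm1$, and
\[
p_e(\bx)\geq(1-O(n^{-3/2}))\frac{(2/\pi)^{1/2}}{|\nu(\bx)|}\geq\frac1{2S}.
\]
\end{lemma}

\begin{proof}
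If $\bx$ has $w$ odd coordinates then $f(\bx)\equiv w(w+1)\cdots(w+e-1)/e!\bmod2$, and this is even by (G1). Hence
\[
p_e(\bx)=\int_{-1/2}^{1/2}\prod_{m\in\cM_e}\cos(\pi u\,m(\bx))\,\mathrm{d}u.
\]
By (G2) and \eqref{eq:cos}, the range $|u|>1/(2X^e)$ contributes $O(\exp(-c_0k^e))$, which is $O(n^{-2}S^{-1})$. In the remaining range the integrand is non-negative. For $|u|\leq\cL/|\nu(\bx)|$ we have $\sum_m|u\,m(\bx)|^4\ll\cL^4n^{-e}$, so there the integrand equals $(1+O(n^{-3/2}))\exp(-\pi^2u^2|\nu(\bx)|^2/2)$. Integrating gives the result.
\end{proof}

\section{Good points are rarely correlated}\label{sec:pairs}

We fix a good point $\bx$ and write $g(\by)=g_e(\bx,\by)$. For $s,t\in\R/\Z$ we define
\[
E(s,t)=\sum_{m\in\cM_e}\|s\,m(\bx)+t\,m(\by)\|^2.
\]
If $\by$ is good, then $f(\bx)$ and $f(\by)$ are always even. Fourier inversion and \eqref{eq:cos} therefore give
\begin{equation}\label{eq:fourier}
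p_e(\bx,\by)\leq\int_{(\R/\Z)^2}\exp(-\pi^2E(s,t)/2)\,\mathrm{d}s\,\mathrm{d}t.
\end{equation}
We study this integral through the compact sets
\[
T_\ell=T_\ell(\by)=\{t\in\R/\Z:E(s,t)\leq\ell\text{ for some }s\}.
\]
The function $E^{1/2}$ is even and subadditive, so $T_\ell-T_\ell\subset T_{4\ell}$. For the same reason, if $\ell\geq1$ then every point within $1/S$ of $T_\ell$ lies in $T_{4\ell}$. We put
\[
L=\lceil n\cL^2\rceil,\qquad\Lambda=\cL^{6d+1},\qquad\delta_\ell=\Lambda\ell^{1/2}X/S,
\]
and $n_1=n-(d+1)k$, $n_2=n-(d+2)k$. Note that $L=o(k^2)$ and $\delta_{16L}\leq n^{-2/5}X^{1-e}$.

By (G2), if $\ell\leq16L$ and $E(s,t),E(s',t)\leq\ell$, then
\begin{equation}\label{eq:unique}
\|s-s'\|\ll\ell^{1/2}k^{-e/2}X^{-e}.
\end{equation}
This deduction uses only the terms of $E$ with $m\in\cM(I_1,\dots,I_e)$.

\subsection{The cost of a prescribed frequency}

Once a few coordinates of $\by$ are known, the condition $t\in T_\ell$ restricts almost every other coordinate separately. The next lemma makes this precise.

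\begin{lemma}\label{lem:pin}
There is a constant $C_0$, depending only on $d$, with the following property. Let $1\leq\ell\leq16L$ and $t_1,\dots,t_a\in\R/\Z$. Let $\cD(\by)$ be the set of integers $|z|\leq2X$ such that
\[
\sum_{i=1}^a\ \sum_{m\in\cM(I_1,\dots,I_{e-1})}\|t_iz\,m(\by)\|^2\leq C_0a\ell/k.
\]
Let $\by\in\cB$ be a random point with independent, but not necessarily uniform, coordinates. Suppose that $\Prob(y_j\in z_0+\cD(\by'))\leq\kappa$ for all $j$, all $z_0\in\Z$ and all fixed good $\by'$. Then
\[
\Prob(\by\in\cG,\ t_1,\dots,t_a\in T_\ell)\leq\exp(o(n))\,\kappa^{n_1}.
\]
\end{lemma}

\begin{proof}
We may assume that $\kappa\leq1$. We condition on the coordinates of $\by$ indexed by $I=I_1\cup\dots\cup I_e$, which determine $\cD(\by)$. We may assume that they extend to some point belonging to the event in question. For each $i$ we can then choose $s_i^*$, depending only on these coordinates, such that the terms of $E(s_i^*,t_i)$ with $m\in\cM(I_1,\dots,I_e)$ have sum at most $\ell$.

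Suppose that $E(s_i,t_i)\leq\ell$ for all $i$. Then all but at most $k$ of the indices $j\notin I$ satisfy
\[
\sum_{i=1}^a\ \sum_{m\in\cM(I_1,\dots,I_{e-1})}\|s_i\,m(\bx)x_j+t_i\,m(\by)y_j\|^2\leq a\ell/k.
\]
By \eqref{eq:unique} we have $k^{e-1}X^{2e}\|s_i-s_i^*\|^2\ll\ell/k$. For these indices the sum is thus still $O(a\ell/k)$ when each $s_i$ is replaced by $s_i^*$. This confines $y_j$ to a set that depends only on $j$ and the conditioned coordinates. If $C_0$ is large enough, any two elements of that set differ by an element of $\cD(\by)$, so the set has probability at most $\kappa$. There are at most $\binom nk=\exp(o(n))$ ways to choose $k$ indices containing the exceptional ones, and at least $n_1$ indices remain.
\end{proof}

Suppose that $a=1$ and $t_1=t$, and that $\by$ is good. We apply (G2) in degree $e-1$ if $e\geq3$, and (G3) if $e=2$. Since $(n/k)^{e/2}=o(\Lambda)$, this gives
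\begin{equation}\label{eq:single}
\|tz\|\leq\delta_\ell\quad\text{for }z\in\cD(\by),
\end{equation}
with no exceptions if $e\geq3$ and at most $X\exp(-\cL^{31})$ exceptions if $e=2$. Accordingly we put $Y=X$ if $e\geq3$, and $Y=\min\{X,\exp(\cL^{31})\}$ if $e=2$.

\begin{lemma}\label{lem:union}
Let $1\leq\ell\leq4L$ and $\kappa_0\geq1/Y$. The probability that $\by$ is good and that some $t\in T_\ell$ satisfies $\kappa(t,3\delta_\ell)\leq\kappa_0$ is at most $(50\kappa_0)^{n_2}$.
\end{lemma}

\begin{proof}
We may assume that $\kappa_0\leq1/50$. Let $t'$ be the multiple of $1/\lceil S\rceil$ nearest to $t$. Then $t'\in T_{4\ell}$, and $\kappa'=\kappa(t',2\delta_\ell)$ is at most $\kappa_0$. By Lemma~\ref{lem:pin} and \eqref{eq:single}, for a given $t'$ we have
\[
\Prob(\by\in\cG,\ t'\in T_{4\ell})\leq\exp(o(n))(\kappa'+1/Y)^{n_1}.
\]
There are $\lceil S\rceil\leq(Y/41)^k$ points $t'$ in all, so those with $\kappa'\leq40/Y$ contribute at most $\exp(o(n))(41/Y)^{n_2}$. If $\kappa>40/Y$, Lemma~\ref{lem:major} shows that the number of $t'$ with $\kappa/2<\kappa'\leq\kappa$ is
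\[
\ll\kappa^{-2}(1+\delta_\ell S/X)\ll n\kappa^{-2}.
\]
Summing over $\kappa=\kappa_0,\kappa_0/2,\dots$, these points contribute at most $\exp(o(n))(2\kappa_0)^{n_2}$.
\end{proof}

\subsection{Large correlations}

Put $\Lambda_G=\Lambda^3$ if $G\leq\exp(\cL^{31})$, and $\Lambda_G=\exp(\cL^{30})$ otherwise. Then $\Lambda_G=G^{o(1)}$ uniformly for $G\geq Q$.

\begin{lemma}\label{lem:tail}
For $Q\leq G\leq X$ we have $\Prob(\by\in\cG,\ g(\by)\geq G)\leq(\Lambda_G/G)^{n_2}$.
\end{lemma}

\begin{proof}
Let $\by$ be good. From Lemma~\ref{lem:one}, \eqref{eq:fourier} and \eqref{eq:unique} we obtain
\[
g(\by)\ll1+(n/k)^{e/2}S\sum_{\ell=1}^L\ell^{1/2}\exp(-4\ell)\meas(T_\ell).
\]
If $g(\by)\geq G$, there is therefore an integer $1\leq\ell\leq L$ with
\begin{equation}\label{eq:measure}
\meas(T_\ell)\geq\frac{\exp(\ell)\,G}{\Lambda S}.
\end{equation}

Suppose first that $G\leq Y$. For each $\ell$ we fix a prime $p\in(P,2P]$, where
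\[
P=\max\left\{\exp(-\ell)\Lambda S/G,\ 2X+1\right\}.
\]
If \eqref{eq:measure} holds, the $p$ translates of $T_\ell$ by multiples of $1/p$ cannot be disjoint. Hence $a/p\in T_{4\ell}$ for some $a$ prime to $p$. The integers $|z|\leq X$ are distinct modulo $p$, so
\[
\kappa(a/p,3\delta_{4\ell})\leq\frac{1+6p\delta_{4\ell}}{2X+1}\ll\frac1X+\frac{\Lambda^2}G\ll\frac{\Lambda^2}G.
\]
We apply Lemma~\ref{lem:union} and sum over $\ell$, which gives the bound $(\Lambda^3/G)^{n_2}$.

It remains to treat the case $e=2$ and $\exp(\cL^{31})<G\leq X$, in which we use $h$ frequencies at once. Fix a prime $p\in(P,2P]$, where now $P=6^h\Lambda S/G$. Then $4X<p\leq n^{3n}$. By \eqref{eq:measure}, some coset of $p^{-1}\Z/\Z$ contains at least $6^h$ points of $T_L$, so $T_{4L}$ contains at least $6^h$ fractions $a/p$. We can choose $a_1/p,\dots,a_h/p$ among them satisfying the hypothesis of (G4), since at each step at most $2\cdot5^{h-1}$ residues are forbidden.

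We apply Lemma~\ref{lem:pin} to these frequencies, with $\ell=4L$. As $hL/k\ll\cL^{28}$, it follows from \eqref{eq:phi} and (G4) that every good $\by'$ satisfies
\[
\frac{\#\cD(\by')}{2X+1}\leq\exp(O(\cL^{28}))\frac p{X^2}\leq\frac{\exp(\cL^{29})}G.
\]
There are at most $p^h=\exp(O(n\cL^{15}))$ choices for the frequencies, and the lemma follows.
\end{proof}

\subsection{A bound for every pair}

In setting (I), Lemma~\ref{lem:tail} leaves $X^{O(k)}$ points $\by$ unaccounted for. When $D=n-1$ the expected number of solutions is less than $X$, so the trivial bound for $g$ will not do for these points. The next result improves on it for every $\by$.

The lattice behind the proof is dual to a lattice of forms vanishing at $\bx$ and $\by$. As in \cite[Section~3.3]{BLS}, we obtain short forms vanishing at a point by multiplying a short linear form by monomials. Here the linear form has coefficients far larger than $1$, and Lemma~\ref{lem:convex} serves to transfer the resulting saving to coefficients $\pm1$.

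\begin{lemma}\label{lem:every}
There is a constant $c>0$ such that, in setting {\rm (I)}, every good $\by\neq\pm\bx$ satisfies
\[
p_e(\bx,\by)\ll X^{-e}\exp(-cn/\cL^9).
\]
\end{lemma}

\begin{proof}
The vectors $\bx$ and $\by$ are primitive, and hence linearly independent. By (G2), some $x_i$ with $i\leq n/2$ is non-zero. We can thus find $j_0$ such that the restrictions $\bx_U,\by_U$ to $U=\{1,\dots,\lfloor n/2\rfloor\}\cup\{j_0\}$ are linearly independent. After relabelling, $J_1,\dots,J_M$ are disjoint from $U$. By (G5) and Lemma~\ref{lem:relation} there is $\ba\in\Z^U$ with $|\ba|\leq n^{10}$ and $\langle\ba,\bx_U\rangle=0\neq\langle\ba,\by_U\rangle$. Choose $i_0\in U$ with $y_{i_0}\neq0$, and put $\Delta=\langle\ba,\by_U\rangle y_{i_0}^{e-2}$. This is a non-zero integer.

For $1\leq b\leq M$, let $\mathscr{N}_b$ be the set of products of a variable indexed by $J_b$ and a monomial of degree $e-1$ in the variables indexed by $U$. Let $E_b$ be the sum of the terms of $E$ with $m\in\mathscr{N}_b$. For $j\in J_b$, the form $\langle\ba,\mathbf{z}_U\rangle z_{i_0}^{e-2}z_j$ involves only monomials in $\mathscr{N}_b$, and different $j$ involve different monomials. This form takes the values $0$ at $\bx$ and $\Delta y_j$ at $\by$. By the Cauchy--Schwarz inequality,
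\begin{equation}\label{eq:relation}
\sum_{j\in J_b}\|t\Delta y_j\|^2\leq n^{20}E_b(s,t).
\end{equation}
The set $\mathscr{N}_b$ contains $\cM(I_1,\dots,I_{e-1},I)$ for a block $I\subset J_b$. By (G2), the vector $w=(m(\bx))_{m\in\mathscr{N}_b}$ is non-zero and some $y_j$ with $j\in J_b$ is non-zero. The form above then shows that $w$ and $w'=(m(\by))_{m\in\mathscr{N}_b}$ are linearly independent. Let $W_b$ be the function attached to them in Lemma~\ref{lem:convex}.

The sets $\mathscr{N}_b$ are disjoint, so \eqref{eq:fourier} and H\"older's inequality give
\begin{equation}\label{eq:holder}
p_e(\bx,\by)\leq\max_b\iint\exp(-\pi ME_b(s,t))\,\mathrm{d}s\,\mathrm{d}t\leq\max_bW_b(M^{1/2}).
\end{equation}
In the other direction, for $A\geq1$ we have
\[
\sum_{z\in\Z}\exp(-\pi A^2(\theta-z)^2)\leq(1+3\exp(-A^2/2))\exp(-A^2\|\theta\|^2).
\]
Since $\#\mathscr{N}_b\leq n^e$, it follows that $W_b(A)\leq2\iint\exp(-A^2E_b)$ whenever $A\geq\cL$.

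Given $t$, let $s_0$ minimise $E_b(s,t)$. Then $4E_b(s,t)\geq\sum_{m\in\mathscr{N}_b}\|(s-s_0)m(\bx)\|^2$, and (G2) yields $\int\exp(-E_b(s,t))\,\mathrm{d}s\ll X^{-e}$. Hence $W_b(\cL)\ll X^{-e}$. Using also \eqref{eq:relation} and (G5) for $\by$, we obtain
\[
W_b(n^{11})\ll X^{-e}\int_0^1\exp\Big(-\sum_{j\in J_b}\|t\Delta y_j\|^2\Big)\mathrm{d}t\ll X^{-e}\exp(-cn/\cL^8).
\]
We now apply Lemma~\ref{lem:convex} with $A=M^{1/2}$, $A_1=\cL$ and $A_2=n^{11}$. Here $\tau\asymp\cL$, so $(A_2/A_1)^\lambda\asymp\cL$ and $1/\cL\leq\lambda\leq1$. The result follows from \eqref{eq:holder}.
\end{proof}

\subsection{The main term}

We call a good point $\by$ \emph{tame} if $\sin\vartheta(\by)\geq1/Q$ and $\kappa(t,3\delta_{4L})>1/Q$ for every $t\in T_{4L}$.

\begin{lemma}\label{lem:tame}
For $0\leq r\leq n/2$ we have $\Exp[g(\by)^r;\ \by\text{ tame}]\leq\mu+O(n^{-1/2})$.
\end{lemma}

\begin{proof}
Let $\by$ be tame. By Lemma~\ref{lem:major}, each $t\in T_{4L}$ lies within $n^{-1/3}X^{-e}$ of an element of $\Q/\Z$ with denominator at most $4Q$. We call this element the \emph{centre} of $t$. Since $Q=n^{o(1)}$, it is unique, and for $t,t'\in T_L$ the centre of $t-t'$ is the difference of their centres.

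Let $q=q(\by)$ be the largest denominator of a centre of a point of $T_{4L}$, and let $\omega$ be the number of centres of points of $T_L$. If $q=1$ then $\omega=1$. If $q\geq2$, choose a prime $p$ with $q<p<2q$, and represent the $\omega$ centres in $[0,1)$. The difference of two distinct centres has a non-zero numerator of modulus less than $q$. The centres are thus distinct modulo $p$, and so
\begin{equation}\label{eq:centres}
\omega\leq2q-1\leq q^{5/3}.
\end{equation}

Let $\rho$ be the cosine of the angle between $\nu(\bx)$ and $\nu(\by)$. By \eqref{eq:inner} we have $|\rho|=\cos^e\vartheta+O(1/n)$. In particular $1-\rho^2\gg Q^{-2}$, and
\begin{equation}\label{eq:rho}
(1-\rho^2)^{-r/2}\leq\exp(O(Q^2))\Psi(\by).
\end{equation}

We next estimate \eqref{eq:fourier}. The region $E>L$ contributes at most $\exp(-L)\ll n^{-2}S^{-2}$. We divide the region $E\leq L$ into $\omega$ parts according to the centre of $t$, and pick a point $(s_0,t_0)$ in each part, taking $(0,0)$ for the centre $0$. Let $(s_0+\beta,t_0+\beta')$ lie in the same part, with $|\beta|,|\beta'|\leq1/2$. Then $|\beta'|\leq2n^{-1/3}X^{-e}$, and (G2) gives
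\[
\min\{1,X^e|\beta|\}^2\ll L/k^e+(X^e\beta')^2\ll n^{-2/3}.
\]
Hence $|\beta m(\bx)+\beta'm(\by)|\leq1/4$ for all $m\in\cM_e$.

Let $v_m\in(-1/2,1/2]$ be congruent to $s_0m(\bx)+t_0m(\by)$ modulo $1$. We discard the monomials with $|v_m|>1/4$, of which there are at most $16L$. Then $E\geq\sum(v_m+\beta m(\bx)+\beta'm(\by))^2$, the sum being over the remaining monomials. Integrating over $(\beta,\beta')\in\R^2$, we see that this part contributes at most $(2/\pi)\Xi^{-1/2}$ to \eqref{eq:fourier}, where $\Xi$ is the Gram determinant of the remaining coordinates of $\nu(\bx)$ and $\nu(\by)$. We have
\[
\Xi=|\nu(\bx)|^2|\nu(\by)|^2\left(1-\rho^2+O(L/n^e)\right),
\]
with no error term for the centre $0$. Together with Lemma~\ref{lem:one} and \eqref{eq:centres}, this proves that
\begin{equation}\label{eq:tame}
g(\by)\leq\frac1{(1-\rho^2)^{1/2}}\times
\begin{cases}
1+O(n^{-3/2})&\text{if }q=1,\\
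(1+o(1))\,q^{5/3}&\text{if }q\geq2.
\end{cases}
\end{equation}

If $q=1$ and $\cos\vartheta<n^{-2/5}$, then $\rho^2\ll n^{-8/5}$ and $g^r\leq1+O(n^{-1/2})$. These points contribute at most $\mu+O(n^{-1/2})$. By \eqref{eq:rho} and Lemma~\ref{lem:angle}, the other points with $q=1$ contribute $O(\exp(-n^{1/5}/20))$.

For $q\geq2$ we must bound the denominator and the angle simultaneously. Divide $[-X,X]\cap\Z$ into intervals containing between $X/Q^3$ and $2X/Q^3$ integers, and call a product of $n$ such intervals a \emph{cell}. Let $\by$ be uniform in a given cell. If $\by$ is tame and $q(\by)=q$, then $T_{16L}$ contains a multiple $t'$ of $1/\lceil S\rceil$ lying within $X^{-e}$ of a reduced fraction $a/q$. There are $n^{O(1)}$ possibilities for $t'$. If $|z|\leq2X$ and $\|t'z\|\leq\delta_{16L}$, then $\|az/q\|\leq3/X$, and so $q\mid z$. By \eqref{eq:single}, Lemma~\ref{lem:pin} applies with
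\[
\kappa=1/q+Q^3/X+Q^3\exp(-\cL^{31})=(1+o(1))/q.
\]
In every cell, the tame points with $q(\by)=q$ therefore have density at most $\exp(o(n))q^{-n_1}$.

Suppose that a cell contains a tame point $\by$, and let $\by'$ be any point of that cell. Then $|\by'-\by|\ll Q^{-3}|\by|$. Hence $\by'\in\mathcal{A}$, $\sin\vartheta(\by')\geq1/(2Q)$ and $\Psi(\by)\leq\exp(o(n))\Psi(\by')$. We sum over the cells, using \eqref{eq:rho} and \eqref{eq:tame}. The points with $q\geq2$ contribute at most
\[
\exp(o(n))\sum_{q\geq2}q^{5n/6-n_1}\cdot\Exp\left[\Psi(\by');\ \by'\in\mathcal{A},\ \sin\vartheta\geq1/(2Q)\right].
\]
The expectation is $O(1)$ by Lemma~\ref{lem:angle}, since $\Psi\ll1$ when $\cos\vartheta<n^{-2/5}$. As $n_1=n-o(n)$, the total is exponentially small.
\end{proof}

\subsection{Proof of the moment bound}

\begin{proof}[Proof of Proposition~\ref{prop:moment}]
Put $r=\alpha n/e\leq n/2$. By Lemmas~\ref{lem:good}, \ref{lem:one} and \ref{lem:tame}, it remains to show that the good points $\by\neq\pm\bx$ which are not tame contribute $O(n^{-1/2})$ to $\Exp\,g^r$.

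By Lemmas~\ref{lem:angle} and \ref{lem:union}, these points have total probability at most $Q^{-3n/4}$. Those with $g\leq Q$ thus contribute at most $Q^{-n/4}$. By Lemma~\ref{lem:tail}, the points with $G\leq g\leq2G$, where $Q\leq G\leq X$, contribute at most $(2G)^{n/2}G^{-3n/4}$. The sum of these bounds over $G=Q,2Q,4Q,\dots$ is $O((4/Q)^{n/4})$.

Finally, the good points with $g>X$ have probability at most $(\Lambda_X/X)^{n_2}$. In setting (II) we use the trivial bound $g\leq1/p_e(\by)\leq2S$. Their contribution is then at most
\[
(2S)^{\alpha n/e}(\Lambda^3/X)^{n_2}=n^{(\alpha/2-\gamma(1-\alpha)+o(1))n},
\]
which is negligible because $\gamma>\alpha/(2-2\alpha)$. In setting (I), Lemmas~\ref{lem:one} and \ref{lem:every} give $g\ll(nX)^e\exp(-cn/\cL^9)$. Since $X=n^n$, the contribution is at most
\[
X^{n-n_2+2}\exp\left(n\cL^{30}-\frac{cn^2}{e\cL^9}\right)=\exp\left(O\left(\frac{n^2}{\cL^{11}}\right)-\frac{cn^2}{e\cL^9}\right),
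\]
which is negligible as well.
\end{proof}

\section{Small solutions are rare}\label{sec:small}

We now bound the first moment over all non-zero points of the box, including the highly structured ones. We confine most coordinates of a point to a set $A$ by means of dissociated sets, a standard device in inverse Littlewood--Offord theory \cite{TV}. We then bound $p_e(\bx)$ in terms of $\#A$, using a smallest gap argument of the kind familiar from sum-product problems.

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Put
\[
K=\lceil\log_2(2nX+1)\rceil,\qquad N=\lfloor n/(K^2\log n)\rfloor,\qquad V=\lfloor cN^{1/2}/K\rfloor,
\]
where $c>0$ is sufficiently small in terms of $d$. Then $N\to\infty$ and $4\Omega\leq V\leq n$.

Let $\bx\in\Z^n$ with $0<|\bx|_\infty\leq X$. A set $B$ of indices is \emph{dissociated} if the subset sums of $(x_i)_{i\in B}$ are distinct. Such a set has at most $K$ elements. Choose $B_1,\dots,B_N$ successively, each being a maximal dissociated subset of the indices not yet used. Let $A$ be the set of integers in $[-X,X]$ which, for every $j\leq N$, can be written as $\sum_{i\in B_j}\varepsilon_ix_i$ with $\varepsilon_i\in\{-1,0,1\}$. By maximality, $x_i\in A$ for every unused index $i$.

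We call the sets $B_j$, together with the coordinates that they index, the \emph{type} of $\bx$. There are $\exp(O(NK^2))=\exp(o(n))$ types. The type determines $A$, and at most $(\#A)^n$ points have a given type. If $A=\{0\}$ there is one such point, and $\bF$ vanishes there with probability at most $2^{-R}$. If $A\neq\{0\}$ we claim that
\begin{equation}\label{eq:small}
p_e(\bx)\leq(\Omega\,\#A)^{-e}\qquad(2\leq e\leq d).
\end{equation}
Granting this, the expected number of zeros of the given type is at most $(\#A)^{n-D}\Omega^{-D}$, and the proposition follows.

To prove \eqref{eq:small}, let $T$ be the set of $u\in\R/\Z$ with $\sum_m\|u\,m(\bx)\|^2\leq dK$, where $m$ runs over the monomials of degree $e$. Fourier inversion and the inequality $|\cos\pi\theta|\leq\exp(-4\|\theta\|^2)$ give
\begin{equation}\label{eq:level}
p_e(\bx)\leq\int_0^1\prod_m|\cos(\pi u\,m(\bx))|\,\mathrm{d}u\leq\meas(T)+\exp(-4dK).
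\end{equation}
For $z\in\Z$, let $\|z\|_T$ be the root mean square of $\|uz\|$ over $u\in T$. This function is even and subadditive, and $\sum_m\|m(\bx)\|_T^2\leq dK$.

Any $e$ of the sets $B_j$ give rise to at most $K^e$ monomials with one variable from each, and different choices give disjoint families of monomials. For some choice, the Cauchy--Schwarz inequality therefore bounds the sum of $\|m(\bx)\|_T$ over the family by
\[
K^{e/2}(dK)^{1/2}\binom Ne^{-1/2}\ll(K/N^{1/2})^e.
\]
Every product of $e$ elements of $A$ is a combination of these values $m(\bx)$ with coefficients in $\{-1,0,1\}$. Let $A'$ be the set of sums of $V$ elements of $A$, so that $\#A'\geq V\#A/2$. If $c$ is small enough, every product $z$ of $e$ elements of $A'$ satisfies $\|z\|_T\leq1/(10e4^e)$.

Let $\delta$ be the smallest positive difference of two elements of $A'$, and let $\Delta=\max A'$. The set $A'$ is symmetric and contains $0$, so $\delta\leq\Delta$ and all differences have modulus at most $2\Delta$. The integers
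\[
z=\sum_{j=0}^{e-1}a_j\,\delta^{e-1-j}(4\Delta)^j\qquad(a_0,\dots,a_{e-1}\in A')
\]
are distinct. Indeed, if $j$ is the last index at which two tuples differ, then that index contributes at least $\delta^{e-j}(4\Delta)^j$ to the modulus of the difference, while the earlier indices contribute at most two thirds of this amount.

Each such $z$ is a signed sum of at most $e4^e$ products of $e$ elements of $A'$. Thus $\|z\|_T\leq1/10$, and so $\int_T\cos(2\pi uz)\,\mathrm{d}u\geq\frac45\meas(T)$. Parseval's identity now gives $\meas(T)\leq2(\#A')^{-e}$. Since $V\#A\leq2^{K+1}$, it follows from \eqref{eq:level} that
\[
p_e(\bx)\leq(2^{e+1}+1)(V\#A)^{-e}\leq(\Omega\,\#A)^{-e},
\]
which is \eqref{eq:small}.
\end{proof}

\end{document}
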